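\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Filt}{\operatorname{Filt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fM}{\mathfrak{M}}
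\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\numberwithin{equation}{section}

\begin{document}

\title[The dimension of Brill--Noether loci]
{The dimension of Brill--Noether loci in moduli spaces of sheaves on $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the Brill--Noether locus of a $\mu$-stable exceptional bundle
in a moduli space of semi-stable sheaves on a $K3$ surface is non-empty,
and we compute its dimension.
The Picard lattice, the polarization, the rank and the Chern classes are arbitrary.
The answer is given by finitely many partition functions of Kostant type
attached to the Mukai lattice.
This removes the minimality condition from the dimension formula
of Yoshioka and Markman.
\end{abstract}
\maketitle

\section{Introduction}

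Let $(X,H)$ be a polarized complex $K3$ surface and
$\overline{M}_H(v)$ the moduli space of Gieseker semi-stable sheaves
with Mukai vector $v$. We regard its points as polystable sheaves.
Fix a $\mu$-stable vector bundle $E_0$ whose Mukai vector $v_0$ satisfies
$\langle v_0^2\rangle=-2$, for example $E_0=\mathcal{O}_X$.
The higher rank Brill--Noether problem asks when the closed subset
\begin{equation}
W^k(v):=\{E\in\overline{M}_H(v)\mid \dim\Hom(E_0,E)\geq k\}
\end{equation}
is non-empty, and what its dimension is.

Yoshioka \cite{Y1} and Markman \cite{Ma} solved the problem when the degree of
$E_0^\vee\otimes E$ is the smallest positive one possible
(see also Leyenson \cite{Le}).
In that case the Brill--Noether strata are Grassmannian bundles over open subsets
of other moduli spaces, and they have the expected dimension.
These bundles underlie Nakajima's $\mathfrak{sl}_2$-action on the homology groups
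\cite{Na} and Yoshioka's actions of larger Lie algebras \cite{Y2}.
Without minimality, $W^k(v)$ can be large even if its expected dimension is negative.
Bayer \cite{Ba} and Feyzbakhsh \cite{Fe} showed that sections of a sheaf are
controlled by its Harder--Narasimhan filtration for a suitable
Bridgeland stability condition, and Farkas, Feyzbakhsh and Rojas \cite{FFR}
used wall-crossing to treat curves on certain elliptic $K3$ surfaces.
Coskun, Nuer and Yoshioka \cite{CNY} studied the cohomology of the
\emph{general} sheaf in Picard rank one. They raised the case of higher Picard rank
and the study of the jumping loci as further problems.
For other surfaces we refer to the survey \cite{CHN} and to \cite{GK}.

In this paper, we shall answer both questions for all $X$, $H$, $v$ and $k$
(Theorem \ref{thm:main}).
To a decomposition $\tau:v=v_1+\dots+v_n$ in the Mukai lattice we attach
\begin{equation}\label{eq:P}
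P_\tau(N):=\text{the coefficient of }\prod_i x_i^{N\theta(v_i)}
\text{ in }\prod_{i<j}\Bigl(1-\frac{x_i}{x_j}\Bigr)^{-\langle v_i,v_j\rangle},
\end{equation}
where $\theta$ is the weight used in the GIT construction of $\overline{M}_H(v)$
and each factor is expanded in powers of $x_i/x_j$.
It is a polynomial in $N$ for $N\gg0$.
If every semi-stable sheaf with Mukai vector $v$ is stable, our formula is
\begin{equation}\label{eq:intro}
\dim W^k(v)=\max_\tau\Bigl\{\deg P_\tau+\sum_i(\langle v_i^2\rangle+2)\Bigr\},
\end{equation}
where $\tau$ runs over an explicit finite set of decompositions with
$v_1=\dots=v_k=v_0$.
In particular, $W^k(v)$ is empty exactly when all these polynomials vanish.
For arbitrary $v$ and $H$ one also takes a maximum over direct sums.
The formula determines the largest value of $h^0$ on $\overline{M}_H(v)$,
as well as its generic value, so it gives a finite numerical test for
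\cite[Problem 1.8]{CNY}.
It does not list the irreducible components of $W^k(v)$.

It is known that $W^k(v)$ is a union of Harder--Narasimhan strata, and the
dimension of a stratum is easy to compute in the stack of all objects.
The difficulty is to decide which strata contain a stable sheaf.
Our main idea is to compactify a stratum by a space of flags,
reduced once for each graded piece.
For flags $E_0\subset E$ of minimal degree, this is the correspondence
used in \cite{Na} and \cite{Y2}.
In general it is singular, but its virtual Hilbert polynomial can still be computed
(section \ref{sect:flag}).
For this we use Halpern-Leistner's localization formula \cite{HL},
in the manner of Karpov and Moreira \cite{KM},
and the vanishing caused by a trivial quotient of the obstruction space
(cf.\ \cite{KL}).
In section \ref{sect:dim} we pass from virtual classes to actual dimensions
by means of the holomorphic $2$-form, in the spirit of Mumford \cite{Mu}.
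Section \ref{sect:ex} contains an existence theorem and an example.
One technical lemma is proved in the appendix.

\section{Moduli of semi-stable objects in a fixed heart}\label{sect:moduli}

{\it Notation.}
Mukai vectors are elements of $\mathbb{Z}\oplus\NS(X)\oplus\mathbb{Z}$,
and $\langle u,u'\rangle=-\chi(u,u')$.
For $B\in\NS(X)_{\mathbb{Q}}$ we write $ue^{-B}=(\rk u,c^B(u),s^B(u))$.
The zero polynomial has degree $-\infty$ and the empty set has dimension $-\infty$.
Operations on complexes are derived. We abbreviate Harder--Narasimhan to HN.

\subsection{Stability conditions}

Fix $\mu\in\mathbb{Q}$, and let $\rho$ be a positive rational multiple of the
linear form $(c_1,H)-\mu\rk$.
Let $\cA\subset\mathbf{D}^b(X)$ be the tilt of the category of coherent sheaves
at the slope $\mu$.
Its objects $E$ have cohomology in degrees $-1$ and $0$,
the sheaf $H^{-1}(E)$ is torsion free with slopes $\leq\mu$, and
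the torsion free quotient of $H^0(E)$ has slopes $>\mu$.

\begin{defn}
A rational linear form $d$ on the Mukai lattice is a \emph{degree function}, if
\begin{enumerate}
\item up to a positive factor and modulo $\rho$, we have $d=s^B-a\rk$
with $(B,H)=\mu$ and $a>0$, and
\item $d(u)<0$ whenever $\langle u^2\rangle=-2$, $\rk u>0$ and $\rho(u)=0$.
\end{enumerate}
\end{defn}

A vector $u$ as in (2) has $s^B(u)\leq1/\rk u$ by the Hodge index theorem.
So (2) needs to be checked only when $(\rk u)^2\leq1/a$.
The degree functions are the rational points of an open convex cone.
By Bridgeland \cite{Br}, $\cA$ is noetherian and $(\cA,-d+\sqrt{-1}\rho)$ is a
stability condition which depends continuously on $d$.
Its slope is $\nu_d:=d/\rho$, and we draw HN polygons in the $(\rho,d)$-plane.
A non-zero object of $\cA$ has $(\rho,d)>(0,0)$ lexicographically.
We shall use the following known facts.

\begin{enumerate}
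\item[(S1)] (\cite[sect.\ 8, 9]{Br})
Locally uniformly in $d$, there are only finitely many $u$ with
$\langle u^2\rangle\geq-2$ and $|\rho(u)|+|d(u)|$ less than a given bound.
The walls for a given $u$ are locally finite.
If $d'$ is close to $d$, then $d'$-semi-stable objects with Mukai vector $u$ are
$d$-semi-stable, and the $d'$-HN factors of a $d$-semi-stable one are
$d$-semi-stable of the same $d$-slope.
\item[(S2)] (\cite{TV}, \cite{To}, \cite[sect.\ 7]{AHH}, \cite{BL})
The objects of $\cA$ with Mukai vector $u$ form a quasi-smooth derived stack
$\fM(u)$ with affine diagonal.
If $\rho(u)>0$, the $d$-semi-stable ones form an open substack $\fM_d(u)$ of finite
type, whose truncation has a proper good moduli space $M_d(u)$.
The HN types for any other degree function give a finite locally closed
stratification of $\fM_d(u)$, and the polygon is upper semi-continuous.
\item[(S3)] (\cite[sect.\ 14]{Br}, \cite[sect.\ 6]{To})
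Let $\rk v\geq0$, $\rho(v)>0$ and $d=\chi-a\rk$ with $a\gg0$.
Then $\fM_d(v)$ is the stack of Gieseker semi-stable sheaves,
so that $M_d(v)=\overline{M}_H(v)$.
\end{enumerate}

\subsection{Technical lemmas}

\begin{lem}\label{lem:quot}
The subobjects $F$ of objects of $\fM_d(u)$ with $d(F)$ bounded below have
finitely many Mukai vectors. The space of subobjects with a given Mukai vector is
proper over $\fM_d(u)$.
\end{lem}

\begin{proof}
The HN factors of $F$ have slope at most $\nu_d(u)$, and $\rho(F)\leq\rho(u)$.
By (S1) only finitely many HN types occur, and by (S2) the $F$ form a bounded family.
The Quot functor is an algebraic space locally of finite type, and it satisfies
the valuative criterion because $\cA$ is noetherian \cite[sect.\ 11]{BL}.
\end{proof}

\begin{defn}
A Mukai vector $u$ is a \emph{Schur vector}, if $\langle u^2\rangle=-2$,
or $\langle u^2\rangle>0$, or $u$ is primitive and isotropic.
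A degree function $d$ is \emph{general} for $u$, if all stable factors of
objects of $\fM_d(u)$ have Mukai vectors proportional to $u$.
\end{defn}

\begin{lem}\label{lem:typical}
Let $u=mu'$ with $u'$ primitive, $m>0$, $\rho(u')>0$ and $\langle u'^2\rangle\geq-2$.
Let $d$ be general for $u$.
Then the following objects, which we call \emph{typical}, form a non-empty dense
open substack of $\fM_d(u)$:
\begin{enumerate}
\item $S^{\oplus m}$, where $S$ is the unique stable object with $v(S)=u'$,
if $\langle u'^2\rangle=-2$;
\item sums of $m$ distinct stable objects with Mukai vector $u'$,
if $\langle u'^2\rangle=0$;
\item stable objects, if $\langle u'^2\rangle>0$.
\end{enumerate}
In particular, for a Schur vector $u$, the stable locus is dense in $M_d(u)$
and has pure dimension $\langle u^2\rangle+2$.
\end{lem}

\begin{proof}
By \cite[sect.\ 6, 7]{BM}, the stack is non-empty, (1) holds, and in case (2)
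every stable factor has Mukai vector $u'$.
Near a polystable object, the truncation of $\fM_d(u)$ is \'etale locally the stack of
representations of the preprojective algebra of the Ext-quiver \cite{Da}.
In case (2) this is a product of quotients of commuting varieties,
whose general points are sums of distinct simple representations.
In case (3) the dimension vector lies in the fundamental region, and
$\langle u^2\rangle+2>\sum_t(m_t^2\langle u'^2\rangle+2)$
for every non-trivial partition $m=\sum_t m_t$.
Hence simple representations are dense by \cite[Thm.\ 1.2]{CB}.
\end{proof}

We call a derived stack of finite type \emph{complete}, if its truncation is proper
and representable over a stack with affine diagonal and a proper good moduli space.
Let $\fX$ be complete, $Y$ a smooth projective variety and $T$ a complex on
$\fX\times Y$ with bounded coherent cohomology.
We write $\chi(\fX,T)\in K(Y)$ for the class of the direct image of $T$.
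If $\fX$ is quasi-smooth, this applies to every perfect complex.

Fix a non-zero holomorphic $2$-form $\omega$ on $X$.
For a perfect complex $E$ on $\fX\times X$ and $e\geq0$, let $E^{[e]}$ be the
complex $E^{\boxtimes e}\boxtimes(E^\vee)^{\boxtimes e}$ on $\fX\times X^{2e}$,
the products being taken over $\fX$.
For a complex $F$ on $\fX$ with bounded coherent cohomology, we set
\begin{equation}
\lambda_e(F):=\int_{X^{2e}}\ch\bigl(\chi(\fX,F\otimes E^{[e]})\bigr)\cdot
\omega^{\boxtimes e}\boxtimes\overline{\omega}^{\boxtimes e}.
\end{equation}
This is additive in $F$ and depends only on the class of $E$ in $K$-theory.

For a family $A$ on $Y\times X$ we set
$\eta(A):=\int_X\ch_2(A)\,\omega\in H^0(Y,\Omega_Y^2)$.
This form can be defined locally on $Y$ by the Atiyah class,
and it is additive in $A$.
Where $A$ is stable, it is the pull-back of Mukai's symplectic form,
up to a non-zero constant (\cite[Chap.\ 10]{HuL}, \cite{KuM}).
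The next lemma is proved in the appendix.

\begin{lem}\label{lem:form}
Let $\fM$ be the truncation of $\prod_{i=1}^n\fM_d(u_i)$ and $M$ its good moduli space.
Let $A_i$ be the universal objects and $E=\bigoplus_iA_i$.
Let $L$ be a line bundle on $M$, and $F$ a coherent sheaf on $\fM$ supported over a
closed subset $Z\subset M$ of dimension $\delta$.
\begin{enumerate}
\item $\lambda_e(F\otimes L^N)$ is a polynomial in $N$ of degree at most $\delta-2e$.
In particular it is zero if $\delta<2e$.
\item Assume that $\delta\geq2e$, that $Z$ is irreducible, and that all $A_i$ are
stable at its generic point.
Then there are a smooth projective variety $Y$ and a morphism $Y\to\fM$ such that
$Y\to M$ is generically finite onto $Z$, say of degree $q$, with the following property.
If $F$ has weight $w\in\mathbb{Z}^n$ for the scalar automorphisms of the $A_i$
and generic length $m$, then the coefficient of $N^{\delta-2e}/(\delta-2e)!$
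in $\lambda_e(F\otimes L^N)$ is the coefficient of $x^{-w}$ in
\begin{equation}\label{eq:leading}
\frac{m}{q}\int_Yc_1(L)^{\delta-2e}
\Bigl(\sum_ix_i\,\eta(A_i)\Bigr)^e\Bigl(\sum_ix_i^{-1}\,\overline{\eta(A_i)}\Bigr)^e.
\end{equation}
\end{enumerate}
\end{lem}

\subsection{The localization formula}

Let $\fX$ be a quasi-smooth derived stack and $\Filt(\fX)$ the stack of maps
$[\mathbb{A}^1/\Gm]\to\fX$.
A finite \emph{$\Theta$-stratification} consists of an increasing exhaustive family of
open substacks $\fX_{\leq\gamma}$ and of open and closed substacks
$\fS_\gamma\subset\Filt(\fX_{\leq\gamma})$, such that
$\fS_\gamma\to\fX_{\leq\gamma}$ is a closed immersion whose image is the complement
of $\fX_{<\gamma}$.
The center $\fZ_\gamma$ is the stack of graded points of $\fS_\gamma$.
On it the tangent complex of $\fX$ splits by weights into a fixed part, a moving part
$\mathbb{T}^+$ tangent to $\fS_\gamma$, and a normal part $\mathbb{T}^-$. We set
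\begin{equation}
K_\gamma:=\Sym\bigl((\mathbb{T}^+)^\vee\oplus\mathbb{T}^-\bigr)\otimes
\det\mathbb{T}^-[-\rk\mathbb{T}^-].
\end{equation}

\begin{thm}[Halpern-Leistner \cite{HL}; see also {\cite[Thm.\ 5.6, Rem.\ 5.7]{KM}}]
\label{thm:HL}
Assume that $\fX$ and all $\fZ_\gamma$ are complete.
For a smooth projective variety $Y$ and a perfect complex $T$ on $\fX\times Y$, we have
$\chi(\fX,T)=\sum_\gamma\chi(\fZ_\gamma,T\otimes K_\gamma)$ in $K(Y)$.
\end{thm}

Here and below only finitely many symmetric powers contribute,
since a complex of non-zero weight for a central $\Gm$ has no cohomology.

\section{A wall-crossing formula for flags}\label{sect:flag}

\subsection{Reduced stacks of flags}

For a sequence $\tau=(v_1,\dots,v_n)$ of Mukai vectors, let $\widetilde{\fF}(\tau)$ be
the derived stack of flags
\begin{equation}
0=F_0\subset F_1\subset\dots\subset F_n=E,\qquad A_i:=F_i/F_{i-1},\quad v(A_i)=v_i
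\end{equation}
in $\cA$. The complex $R_{ij}:=\RHom_X(A_j,A_i)[1]$ on $\prod_i\fM(v_i)$ is perfect of
amplitude $[-1,1]$ and of rank $\langle v_i,v_j\rangle$.
The morphism $\widetilde{\fF}(\tau)\to\prod_i\fM(v_i)$ is a tower of total spaces of the
complexes $\RHom_X(A_j,F_{j-1})[1]$.
Hence $\widetilde{\fF}(\tau)$ is quasi-smooth, its tangent complex is filtered with
graded pieces $R_{ij}$, $i\leq j$, and its obstruction space surjects onto
$\bigoplus_i\Ext^2(A_i,A_i)$.

Let $\mathbb{D}:=0\times_{\mathbb{A}^1}0$.
The derived Picard stack of $X$ is the product of its truncation and $\mathbb{D}$.
So the determinant gives a morphism $\fM(u)\to\mathbb{D}$, and on obstruction spaces
it is the trace $\Ext^2(A,A)\to H^2(X,\mathcal{O}_X)$ \cite{STV}.
The trace is dual to the inclusion of the scalars, so it is surjective for $A\neq0$.

\begin{defn}
Assume that $\rho(v_i)>0$ for all $i$.
We define $\fF(\tau)$ to be the derived fiber over the origin of the morphism
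$\widetilde{\fF}(\tau)\to\mathbb{D}^n$ given by $A_1,\dots,A_n$.
We denote by $\fF_d(\tau)$ the open substack where $E$ is $d$-semi-stable,
and similarly for $\widetilde{\fF}_d(\tau)$.
\end{defn}

The stack $\fF(\tau)$ is quasi-smooth and has the same truncation as
$\widetilde{\fF}(\tau)$. By Lemma \ref{lem:quot}, $\fF_d(\tau)$ is proper over
$\fM_d(\sum_iv_i)$, hence complete.
For $n=1$ we get the usual reduced stack $\fF_d(u)$,
which is smooth at stable objects.

\begin{lem}\label{lem:vanish}
Let $\fX$ be complete and quasi-smooth. If there is a morphism $\fX\to\mathbb{D}$ which
is surjective on all obstruction spaces, then $\chi(\fX,T)=0$ for every perfect $T$.
\end{lem}

\begin{proof}
The fiber $\fX'$ over the origin is complete and quasi-smooth.
The triangle $\mathbb{C}[1]\to\mathcal{O}_{\mathbb{D}}\to\mathbb{C}$ pulls back to
$\mathcal{O}_{\fX'}[1]\to\mathcal{O}_{\fX}\to\mathcal{O}_{\fX'}$.
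Thus $\chi(\fX,T)=\chi(\fX',T)-\chi(\fX',T)$.
\end{proof}

Let $d_0,d_1$ be degree functions and $\rho(v)>0$. Choose $\zeta\in K(X)$ such that
\begin{equation}\label{eq:theta}
\theta(u):=\chi(u\otimes\zeta)\ \text{ is a positive multiple of }\
\rho(u)d_1(v)-\rho(v)d_1(u),
\end{equation}
and set $\ell:=\det\mathbf{R}\Gamma(X,E\otimes\zeta)$.
On a stack of flags, $\ell$ is pulled back from $\prod_i\fM(v_i)$,
and the scalars of $A_i$ act on it with weight $\theta(v_i)$.
On the truncation of $\fM_{d_1}(v)$ it descends to $M_{d_1}(v)$,
because the automorphisms of polystable objects act trivially on it.

\begin{thm}\label{thm:flag}
Let $\tau=(v_1,\dots,v_n)$ satisfy $\sum_iv_i=v$, $\rho(v_i)>0$ and
$\nu_{d_0}(v_1)\geq\dots\geq\nu_{d_0}(v_n)$.
Let $Y$ be a smooth projective variety and $T$ a perfect complex on
$\prod_i\fM(v_i)\times Y$. Then for $N\gg0$,
\begin{equation}\label{eq:flag}
\chi(\fF_{d_1}(\tau),T\otimes\ell^N)=
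\chi\Bigl(\prod_i\fF_{d_0}(v_i),\,
T\otimes\ell^N\otimes\bigotimes_{i<j}\Sym R_{ij}^\vee\Bigr).
\end{equation}
The right hand side does not change if $d_0$ is replaced by a nearby degree function.
\end{thm}

\subsection{Proof of Theorem \ref{thm:flag}}

(I) We first stratify a stack of flags near a wall.
Let $\tau$ be any sequence with $\rho(v_i)>0$, let $\fX:=\fF_d(\tau)$,
and let $d'$ be close to $d$.
For a point $F_\bullet$ of $\fX$, let $G_\bullet$ be the $d'$-HN filtration of $E$.
The \emph{position} of $F_\bullet$ is the matrix $\gamma=(u_{ij})$ given by
\begin{equation}
u_{ij}:=v\bigl((F_i\cap G_j)/(F_{i-1}\cap G_j+F_i\cap G_{j-1})\bigr).
\end{equation}
Its $j$-th column $\gamma_j$ is the type of the flag induced on $G_j/G_{j-1}$.

\begin{lem}\label{lem:strata}
The positions define a finite $\Theta$-stratification of $\fX$.
The center $\fZ_\gamma$ is the derived fiber of the morphism
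$\prod_j\widetilde{\fF}_{d'}(\gamma_j)\to\mathbb{D}^n$ given by the objects
$\bigoplus_jA_{ij}$, where $A_{ij}$ is the $i$-th graded piece of the $j$-th flag.
\end{lem}

\begin{proof}
There are finitely many types of $G_\bullet$.
Since $F_i/(F_i\cap G_j)$ embeds in the $d$-semi-stable object $E/G_j$,
the number $d(F_i\cap G_j)$ is bounded below.
So there are finitely many positions by Lemma \ref{lem:quot}.
We order them first by the area under the $d'$-HN polygon,
breaking ties between different HN types in a fixed way.
For equal HN types we use the lexicographic order of $\sum_{i,j}(\rho,d)(F_i\cap G_j)$,
and we break the remaining ties arbitrarily.

Let $\fB_\gamma$ be the classical stack of the following data:
a point $F_\bullet$ of $\fX$, a flag $G_\bullet$ in $E$ with the Mukai vectors
prescribed by $\gamma$, and subobjects $C_{ij}\subset E$ with Mukai vectors
$\sum_{i'\leq i,\,j'\leq j}u_{i'j'}$ such that $C_{ij}\to E/F_i\oplus E/G_j$ vanishes.
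The vanishing is a closed condition,
so $\fB_\gamma$ is proper over $\fX$ by Lemma \ref{lem:quot}.

Take a point of $\fB_\gamma$. If $G_\bullet$ is not the HN filtration,
then the HN polygon of $E$ has larger area than that of $\gamma$.
If $G_\bullet$ is the HN filtration and $C_{ij}\neq F_i\cap G_j$ for some $i,j$,
then the lexicographic invariant is larger than that of $\gamma$.
In the remaining case the position is $\gamma$.
Hence the points of position $>\gamma$ form the union of the images of the
$\fB_{\gamma'}$, $\gamma'>\gamma$, and its complement $\fX_{\leq\gamma}$ is open.
Over $\fX_{\leq\gamma}$, the morphism from $\fB_\gamma$ is injective,
and its image is the set of points of position $\gamma$.

It is also unramified there. Indeed a first order deformation of $G_j$ lies in
$\Hom(G_j,E/G_j)=0$. One of $C_{ij}$ is a map $C_{ij}\to E/C_{ij}$ killed by the
injection $E/C_{ij}\to E/F_i\oplus E/G_j$, so it is zero.
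Thus we have a closed immersion.
The same injectivity shows that the $C_{ij}$ are nested in families,
and their bigraded pieces are flat since the fibers lie in $\cA$.
The associated graded of a point of position $\gamma$ is $d$-semi-stable by (S1)
and again has position $\gamma$.
By the Rees construction, $\fB_\gamma\times_\fX\fX_{\leq\gamma}$ is therefore the
truncation of the open and closed substack of $\Filt(\fX_{\leq\gamma})$
on which the piece of weight $-j$ is a flag of type $\gamma_j$.
The description of the center follows, because taking graded points commutes with
fiber products and does not change the affine scheme $\mathbb{D}$.
\end{proof}

(II) We next cross one wall.
For $I\subset\{1,\dots,n\}$, let $\tau_I$ be the corresponding subsequence and $v_I$
its sum. For an ordered partition $\pi=(I_1,\dots,I_p)$ of $\{1,\dots,n\}$,
write $\pi(i)=b$ if $i\in I_b$, and set
\begin{gather}
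K_\pi:=\bigotimes_{\substack{i<j\\ \pi(i)<\pi(j)}}\Sym R_{ij}^\vee\ \otimes
\bigotimes_{\substack{i<j\\ \pi(i)>\pi(j)}}
\bigl(\Sym R_{ij}\otimes\det R_{ij}[-\rk R_{ij}]\bigr),\\
\Phi_d(\pi,T):=\chi\Bigl(\prod_b\fF_d(\tau_{I_b}),\,T\otimes K_\pi\Bigr).
\end{gather}
Let $\Gm$ act on $A_i$ with weight $-\pi(i)$.
This action is central on $\prod_b\fF_d(\tau_{I_b})$,
and every complex under a symbol $\Sym$ has negative weight.
Hence $\Phi_d(\pi,T)$ is well defined.

\begin{lem}\label{lem:wall}
For $d'$ close to $d$, we have $\Phi_d(\pi,T)=\sum_{\pi'}\Phi_{d'}(\pi',T)$.
Here $\pi'$ runs over the ordered partitions obtained by replacing each block of $\pi$
by an ordered partition of it whose parts $I$ have equal $\nu_d(v_I)$ and strictly
decreasing $\nu_{d'}(v_I)$.
\end{lem}

\begin{proof}
We apply Theorem \ref{thm:HL} and Lemma \ref{lem:strata} to one factor
$\fF_d(\tau_{I_b})$ after another. The centers are complete by Lemma \ref{lem:quot}.
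The obstruction space of $\prod_j\widetilde{\fF}_{d'}(\gamma_j)$ surjects by the traces
onto $\bigoplus_{u_{ij}\neq0}\mathbb{C}$, and the obstruction space of $\fZ_\gamma$
is the subspace on which the traces in each row add up to zero.
Suppose that a row has two non-zero entries, one of them $u_{ij}$.
Then $A_{ij}$ gives a morphism $\fZ_\gamma\to\mathbb{D}$ which is surjective on
obstruction spaces, and $\gamma$ contributes zero by Lemma \ref{lem:vanish}.

Otherwise $\gamma$ is given by an ordered partition $(J_1,J_2,\dots)$ of $I_b$
as in the statement, and $\fZ_\gamma=\prod_c\fF_{d'}(\tau_{J_c})$.
Let $i<j$ lie in different parts. Then $R_{ij}$ is a graded piece of $\mathbb{T}^+$ if
the part of $i$ comes first, and of $\mathbb{T}^-$ if it does not.
These are all the moving pieces.
So multiplying $K_\pi$ by $K_\gamma$ gives the class $K_{\pi'}$ of the refined partition.
\end{proof}

For $\pi_0:=(\{1\},\dots,\{n\})$, the lemma says that $\Phi_d(\pi_0,T)$ is locally
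constant in $d$. This is the last assertion of the theorem.

(III) Finally we move along the segment $d_t:=(1-t)d_0+td_1$. Set
\begin{equation}
\Psi_t:=\sum_\pi\Phi_{d_t}(\pi,T\otimes\ell^N),
\end{equation}
where $\pi$ runs over the ordered partitions with
$\nu_{d_t}(v_{I_1})>\dots>\nu_{d_t}(v_{I_p})$.
The stacks $\fM_{d_t}(v_I)$ and the order of the slopes $\nu_{d_t}(v_I)$
change only at finitely many $t$, and these are rational.
By Lemma \ref{lem:wall} at these points, $\Psi_0=\Psi_1$.

Let $t=0$. If the $v_i$, $i\in I$, do not all have the same slope,
then the first step of a flag of type $\tau_I$ destabilizes it,
and $\fF_{d_0}(\tau_I)$ is empty.
So only the partition into maximal intervals of equal slope contributes.
For such an interval $I$, the total object of a flag is semi-stable if and only if its
graded pieces are.
Hence $\fF_{d_0}(\tau_I)$ is the whole tower of total spaces over
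$\prod_{i\in I}\fF_{d_0}(v_i)$.
The direct image of the structure sheaf of the total space of a complex $R$ is
$\Sym R^\vee$. Therefore $\Psi_0$ is the right hand side of \eqref{eq:flag}.

Let $t=1$ and $p\geq2$. For the central $\Gm$ above, the weights of $T\otimes K_\pi$ are
bounded above, and by \eqref{eq:theta} the weight of $\ell$ is
\begin{equation}
-\sum_bb\,\theta(v_{I_b})=\sum_{b<p}\theta(v_{I_1}+\dots+v_{I_b})<0.
\end{equation}
So the term of $\pi$ vanishes for $N\gg0$,
and $\Psi_1$ is the left hand side of \eqref{eq:flag}. \qed

\section{The dimension of the Brill--Noether locus}\label{sect:dim}

Let $E_0$ be as in the introduction and $r_0:=\rk E_0$. We set
\begin{equation}
\deg u:=(r_0c_1(u)-\rk u\cdot c_1(E_0),H).
\end{equation}
Let $v$ be a Mukai vector such that $\rk v$ and $\deg v$ are non-negative and
not both zero. Nothing is lost by this assumption:
$\Hom(E_0,E)=0$ for a semi-stable sheaf of negative degree,
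and its dimension is constant on $0$-dimensional sheaves of a given length.
For a rational number $\varepsilon>0$ and integers $l>m$, we set
\begin{equation}\label{eq:data}
\begin{split}
\rho(u)&:=\deg u+\varepsilon\rk u,\qquad d_0(u):=2r_0\chi(v_0,u)-3\rk u,\\
\theta(u)&:=\chi(u(lH))\chi(v(mH))-\chi(u(mH))\chi(v(lH)).
\end{split}
\end{equation}
Note that $d_0(v_0)/\rho(v_0)=1/\varepsilon$.

\begin{defn}
Let $\cT^k(v)$ be the set of sequences $\tau=(v_1,\dots,v_n)$ of Schur vectors with
$\rho(v_i)>0$ such that
\begin{equation}
\sum_iv_i=v,\qquad v_1=\dots=v_k=v_0,\qquad
\frac1\varepsilon\geq\frac{d_0(v_1)}{\rho(v_1)}\geq\dots\geq\frac{d_0(v_n)}{\rho(v_n)}.
\end{equation}
With $P_\tau$ as in \eqref{eq:P}, we set
\begin{equation}
e(\tau):=\frac12\sum_i(\langle v_i^2\rangle+2),\qquad
D^k(v):=\max_{\tau\in\cT^k(v)}\{\deg P_\tau+2e(\tau)\}.
\end{equation}
\end{defn}

\begin{thm}\label{thm:main}
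Let $\varepsilon$ be sufficiently small and $l\gg m\gg0$.
Then for every $k\geq0$, the set $\cT^k(v)$ is finite,
each $P_\tau(N)$ is a polynomial for $N\gg0$, and the following hold.
\begin{enumerate}
\item If every semi-stable sheaf with Mukai vector $v$ is stable,
then $\dim W^k(v)=D^k(v)$.
\item In general,
\begin{equation}
\dim W^k(v)=\max\sum_bD^{k_b}(w_b).
\end{equation}
The maximum is over the finitely many decompositions $v=\sum_bw_b$, $k=\sum_bk_b$
such that $k_b\geq0$, $\langle w_b^2\rangle\geq-2$, and the Hilbert polynomial of
$w_b$ is a positive multiple of that of $v$.
\end{enumerate}
\end{thm}

\subsection{Harder--Narasimhan loci}

We first treat an arbitrary heart $\cA$ as in section \ref{sect:moduli},
with arbitrary degree functions $d_0,d_1$, and with $\theta$ as in \eqref{eq:theta}.
A \emph{$d_0$-type} is a sequence of Schur vectors satisfying the assumptions of
Theorem \ref{thm:flag}.
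Let $W_\tau\subset M_{d_1}(v)$ be the image of $\fF_{d_1}(\tau)$, which is closed.
For $\xi\in\mathbb{Z}^n$ with $\sum_i\xi_i=0$, let $P_\tau^\xi(N)$ be the coefficient of
$\prod_ix_i^{N\theta(v_i)+\xi_i}$ in the product \eqref{eq:P}.

\begin{prop}\label{prop:lower}
For every $d_0$-type $\tau$, the function $P^\xi_\tau(N)$ is a polynomial for $N\gg0$,
and $\dim W_\tau\geq\deg P_\tau^\xi+2e(\tau)$.
\end{prop}

\begin{proof}
Put $e_i:=\langle v_i^2\rangle/2+1$ and $e:=e(\tau)=\sum_ie_i$.
Choose a perfect complex $T_\xi$ on $\prod_i\fM(v_i)$ of weight $\xi$ and of constant
non-zero rank. For example, take a tensor product of complexes
$\mathbf{R}\Gamma(X,A_i(m'H))$, $m'\gg0$, and of their duals;
for $\xi=0$ take $\mathcal{O}$.
We apply Theorem \ref{thm:flag} to $T=T_\xi\otimes(\bigoplus_iA_i)^{[e]}$ and $Y=X^{2e}$.
On the right hand side we replace $d_0$ by a nearby $d$ which is general for all $v_i$.

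By Lemma \ref{lem:typical}, each component of $\prod_iM_d(v_i)$ has dimension $2e$ and
is generically stable, so $\prod_i\fF_d(v_i)$ is generically smooth.
We evaluate $\lambda_e$ on the right hand side by Lemma \ref{lem:form},
for each fixed $N$ and with $L$ trivial.
Since $\eta(A_i)^{e_i+1}=0$, the expression \eqref{eq:leading} is independent of $x$.
It is positive for $m>0$, since $\sum_i\eta(A_i)$ is generically symplectic.
So only the generic rank of the part of weight $0$ matters.
This rank is the constant term of
\begin{equation}
\rk T_\xi\cdot\prod_ix_i^{N\theta(v_i)+\xi_i}
\prod_{i<j}(1-x_j/x_i)^{-\langle v_i,v_j\rangle},
\end{equation}
which is $\rk T_\xi\cdot P^\xi_\tau(N)$.
Let $p:\fF_{d_1}(\tau)\to\fM_{d_1}(v)$ be the projection.
As $E$ and $\bigoplus_iA_i$ have the same class on the stack of flags, we get
\begin{equation}\label{eq:key}
\lambda_e(\mathbf{R}p_*T_\xi\otimes\ell^N)=c\,P_\tau^\xi(N),\qquad N\gg0,
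\end{equation}
with a constant $c\neq0$.
The cohomology sheaves of $\mathbf{R}p_*T_\xi$ are coherent, finite in number
and supported over $W_\tau$. Now apply Lemma \ref{lem:form} (1) with $L=\ell$.
\end{proof}

For a polygon $\Pi$, let $W(\Pi)\subset M_{d_1}(v)$ be the image of the closed substack of
objects whose $d_0$-HN polygon lies on or above $\Pi$.
If $d_0$ is general for the entries of an HN type $\alpha$, we define the
\emph{refinement} of $\alpha$ as follows: each entry $mu'$ with $u'$ primitive and
$\langle u'^2\rangle\leq0$ is replaced by $m$ copies of $u'$. It is a $d_0$-type.

\begin{prop}\label{prop:upper}
Assume that $\ell$ is ample on $M_{d_1}(v)$ and that $d_0$ is general for all $d_0$-HN
factors of objects of $\fM_{d_1}(v)$.
Assume that $W(\Pi)$ is non-empty and that its properly semi-stable part has smaller
dimension. Then there is an object of $\fM_{d_1}(v)$ whose HN type $\alpha$ lies on or
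above $\Pi$, such that the refinement $\tau$ of $\alpha$ satisfies
\begin{equation}
\dim W(\Pi)=\deg P_\tau+2e(\tau).
\end{equation}
\end{prop}

\begin{proof}
Put $\delta:=\dim W(\Pi)$, and let $V_\alpha$ be the locus of $d_1$-stable objects of
HN type $\alpha$. Among the types on or above $\Pi$ with $\dim V_\alpha=\delta$, we choose
$\alpha$ whose polygon has the largest area. Put $e:=e(\tau)$.
An object with a flag of type $\tau$ either has HN type $\alpha$, in which case the
flag refines the HN filtration, or has a higher polygon.
Hence $V_\alpha\subset W_\tau\subset W(\Pi)$ and $\dim(W_\tau\setminus V_\alpha)<\delta$.

For HN factors $B_i,B_j$ with $i<j$, we have $\Ext^2(B_j,B_i)=\Hom(B_i,B_j)^\vee=0$.
So the HN stratum is smooth over $\prod_j\fM_{d_0}(\alpha_j)$.
By Lemma \ref{lem:typical}, the objects all of whose factors are typical are dense in
$V_\alpha$. Thus we can remove from $W_\tau$ a closed subset of dimension less than $\delta$
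so that the remainder $V$ consists of stable objects of type $\alpha$
with typical factors.

Over $V$, the truncation of $p$ is a smooth morphism onto the smooth HN stratum.
Its fiber is a product, with a set of $m!$ orderings for each factor as in
Lemma \ref{lem:typical} (2), and the variety $\mathrm{Fl}_m$ of complete flags in
$\mathbb{C}^m$ for each factor $S^{\oplus m}$.
Let $\mathrm{Ob}$ be the obstruction bundle of $\fF_{d_1}(\tau)$ over $V$.
It is the direct sum of the contributions of the HN factors, by the vanishing above.
A stable factor or a sum of distinct isotropic stable objects contributes only traces,
and these have been removed.
A factor $S^{\oplus m}$ contributes the bundle of endomorphisms of $\mathbb{C}^m$ which
lower the flag, that is, $\Omega^1_{\mathrm{Fl}_m}$.
The class of the derived structure sheaf is $\sum_i(-1)^i\Lambda^i\mathrm{Ob}^\vee$.
By the Riemann--Roch theorem on a fiber, the class of $\mathbf{R}p_*\mathcal{O}$ has
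generic length
\begin{equation}
\kappa=\int_{\text{fiber}}c_{\mathrm{top}}(\mathrm{Ob})=\pm\prod m!\neq0
\end{equation}
along every component of $V$, with the same $\kappa$ for all of them.

On the finite \'etale cover of $V$ which orders the isotropic summands,
$\eta(E)=\sum_i\eta(A_i)$ is the pull-back by a smooth morphism of a symplectic form in
dimension $2e$. Hence $\eta(E)^e\neq0$ on every component, and $\delta\geq2e$.
As $\ell$ is ample, the integrals
$\int_Yc_1(\ell)^{\delta-2e}\eta(E)^e\overline{\eta(E)}{}^e$ attached to the
$\delta$-dimensional components by Lemma \ref{lem:form} (2) are all positive.
Therefore the left hand side of \eqref{eq:key}, for $\xi=0$,
has degree exactly $\delta-2e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We return to \eqref{eq:data}.
Put $B_0:=c_1(E_0)/r_0$ and $\mu:=(B_0,H)-\varepsilon/r_0$,
so that $\rho=r_0((c_1,H)-\mu\rk)$.
Since $v_0e^{-B_0}=(r_0,0,1/r_0)$, we have
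\begin{equation}\label{eq:chi}
\chi(v_0,u)=r_0s^{B_0}(u)+\rk u/r_0.
\end{equation}
Hence $d_0/2r_0^2\equiv s^B-a\rk$ modulo $\rho$, where
\begin{equation}
B=B_0-\varepsilon'H,\qquad a=\frac1{2r_0^2}-\frac{\varepsilon'^2(H^2)}2,\qquad
\varepsilon'=\frac{\varepsilon}{r_0(H^2)}.
\end{equation}
If $\varepsilon$ is small, no vector of positive rank at most $1/\sqrt a$ has $\rho=0$,
because $\deg$ takes integer values. So $d_0$ is a degree function.
The entries of sequences in $\cT^k(v)$ have bounded $\rho$ and $d_0$,
and $\rho$ takes discrete values. By (S1), $\cT^k(v)$ is finite.

The form $\theta$ in \eqref{eq:data} is a combination of $\rk$, $\rho$ and $\chi$
which vanishes at $v$.
Put $f(t):=\chi(v(tH))$ and $g(t):=t^2(H^2)/2+t\mu$.
Restricting $\theta$ to $\rho=0$, we see that it satisfies \eqref{eq:theta} for
\begin{equation}
d_1:=\chi-a_1\rk,\qquad a_1:=\frac{g(l)f(m)-g(m)f(l)}{f(l)-f(m)}.
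\end{equation}
Since $f(t)=\chi(v)+g(t)\rk v+t\rho(v)/r_0$, we have $a_1\to\infty$ as $l>m\to\infty$.
So $M_{d_1}(v)=\overline{M}_H(v)$ by (S3).
The line bundle $\ell$ is the ample one given by the GIT construction
(\cite{Si}, \cite[sect.\ 4.3]{HuL}).

The next lemma is a variant of the technique of \cite{Ba} and \cite{Fe}.

\begin{lem}\label{lem:E0}
Let $\varepsilon$ be small and $d$ a degree function close to $d_0$.
Let $E$ be $E_0$ or a semi-stable sheaf with Mukai vector $v$.
Then every $d$-stable subobject $A\subset E$ with $\nu_d(A)\geq\nu_d(v_0)$ is
isomorphic to $E_0$. In particular $E_0$ is $d$-stable.
\end{lem}

\begin{proof}
We may assume that $d=s^B-a\rk$, with $(B,a)$ close to $(B_0,1/2r_0^2)$.
Then $\nu_d(v_0)$ is positive and tends to $\infty$ as $\varepsilon\to0$.
The object $A$ is a sheaf, and the kernel $H^{-1}(E/A)$ of the sheaf homomorphism
$A\to E$ is torsion free.
So the torsion of $A$ embeds in $E$, and $A$ has no $0$-dimensional subsheaf.
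If $\rk A=0$, then $A$ is a subsheaf of the $1$-dimensional semi-stable sheaf $E$,
and $\nu_d(A)$ is bounded above independently of $\varepsilon$. This is impossible.

Thus $r:=\rk A>0$ and $s^B(A)>ar$.
We have $0<(c^B(A),H)\leq(c^B(E),H)$ and
\begin{equation}\label{eq:bog}
2rs^B(A)-2\leq(c^B(A)^2)\leq(c^B(A),H)^2/(H^2).
\end{equation}
These inequalities bound $r$ and $s^B(A)$, and then $c^B(A)$.
So $v(A)$ lies in a finite set which is independent of $\varepsilon$, $B$ and $a$.
For small $\varepsilon$, a vector $u$ of this set has $\rho(u)<0$ if $\deg u<0$, and
$\nu_d(u)<\nu_d(v_0)$ if $\deg u>0$. Hence $\deg A=0$.
Since $A\in\cA$ and $r$ is bounded,
$A$ is then torsion free and $\mu$-semi-stable for small $\varepsilon$.

The assumption now reads $s^B(A)/r\geq s^B(v_0)/r_0$.
By finiteness, for $B$ close to $B_0$ it implies $s^{B_0}(A)\geq r/r_0^2$.
By \eqref{eq:chi}, $\chi(E_0,A)>0$, so there is a non-zero homomorphism between $E_0$ and
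$A$ in one direction. As $E_0$ is $\mu$-stable, it has rank $r_0$, and $r\geq r_0$.
On the other hand, \eqref{eq:bog} for $B_0$ gives $r\leq r_0$,
with equality only if $v(A)=v_0$.
So the homomorphism is an injection between sheaves with the same Mukai vector,
hence an isomorphism.
\end{proof}

(I) We show that $\dim W^k(v)\geq D^k(v)$.
Let $\tau\in\cT^k(v)$, and let $E$ be a semi-stable sheaf with a flag of type $\tau$.
By Lemma \ref{lem:E0}, no subobject of $E$ has larger $d_0$-slope than $E_0$.
Hence $F_k$ is $d_0$-semi-stable with Mukai vector $kv_0$.
Since $E_0$ is stable of the same slope,
both $\Hom(E_0,F_k)$ and $\Hom(F_k,E_0)$ have dimension at most $k$.
The sum of their dimensions is at least $\chi(E_0,F_k)=2k$.
So $\dim\Hom(E_0,F_k)=k$, and $W_\tau\subset W^k(v)$.
Now apply Proposition \ref{prop:lower}.

(II) Assume that $W^k(v)$ is non-empty and that its properly semi-stable part has
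smaller dimension.
For $d$ near $d_0$, the $d$-HN factors of our sheaves have slope at most $\nu_d(v_0)$,
so their values of $\rho$ and $d$ are bounded.
By (S1), there is a finite set $\Sigma$ containing $v_0$ and the Mukai vectors of all
stable factors of semi-stable objects subject to these bounds.
We choose $d$ near $d_0$ so that non-proportional elements of $\Sigma$ have different
$d$-slopes, and so that strict inequalities between their $d_0$-slopes are preserved.
Then $d$ is general for all HN factors.

If $\Hom(E_0,E)\neq0$, the first $d$-HN factor of $E$ has the slope of $E_0$.
So it is $E_0^{\oplus h}$, and $h=\dim\Hom(E_0,E)$.
Thus $W^k(v)=W(\Pi)$, where $\Pi$ has the vertices $0$, $k(\rho(v_0),d(v_0))$ and
$(\rho(v),d(v))$.
We apply Proposition \ref{prop:upper} to $d$ and $d_1$.
The resulting $\tau$ begins with at least $k$ copies of $v_0$, and its $d_0$-slopes are
weakly decreasing and at most $1/\varepsilon$ by the choice of $d$.
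Hence $\tau\in\cT^k(v)$ and $\dim W^k(v)\leq D^k(v)$.
Together with (I), this proves (1).

(III) By the Hodge index theorem, only finitely many $w_b$ occur in (2).
We choose $\varepsilon$, $l$ and $m$ suitable for all partial sums of such decompositions.
The direct sum morphism is finite and maps $\prod_bW^{k_b}(w_b)$ into $W^k(v)$.
With (I), this gives the inequality $\geq$ in (2).
We prove the other one by induction on $\rho(v)$.
In the situation of (II), there is a stable sheaf, so $\langle v^2\rangle\geq-2$ and the
trivial decomposition suffices.
Otherwise $W^k(v)$ has the same dimension as its properly semi-stable part.
This part is a finite union of images of products $W^{k'}(v')\times W^{k''}(v'')$
with $v=v'+v''$ and $k=k'+k''$, to which the induction hypothesis applies. \qed

\begin{rem}
A suitable $\varepsilon$ can be read off from the finite set in the proof of
Lemma \ref{lem:E0}.
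The integers $l,m$ affect $\deg P_\tau$ only through $a_1$.
Since a partition function of type $A$ is piecewise polynomial,
$\deg P_\tau$ is constant for $a_1\gg0$, and $a_1$ may be treated as a large
indeterminate. So the formula is a finite computation.
\end{rem}

\begin{cor}
The dimension of $W^k(v)$ depends only on $k$, the lattice $\NS(X)$ and the classes
$H$, $v_0$, $v$.
If $\overline{M}_H(v)$ is non-empty, then the maximum of $\dim\Hom(E_0,E)$ is the
largest $k$ for which the formula of Theorem \ref{thm:main} is not $-\infty$.
If $\overline{M}_H(v)$ is irreducible, then the generic value is the largest $k$ for which
the formula takes the same value as for $k=0$.
\end{cor}

\section{Examples}\label{sect:ex}

\subsection{Quivers and an existence theorem}

Let $\tau\in\cT^k(v)$. Assume that equal $(-2)$-vectors in $\tau$ are consecutive and that
$\langle v_i,v_j\rangle\geq0$ whenever $v_i\neq v_j$.
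We form a quiver with a vertex of dimension $h$ for each maximal run of $h$ equal
$(-2)$-vectors, and a vertex of dimension $1$ for each other entry.
There are $\langle v_i,v_j\rangle$ arrows from the vertex of $v_j$ to each earlier vertex,
that of $v_i$.
Let $Q_\tau$ be King's projective moduli space \cite{Ki} of representations all of whose
subrepresentations have $\theta\geq0$.

\begin{prop}\label{prop:quiver}
We have $\dim W^k(v)\geq\dim Q_\tau+2e(\tau)$.
\end{prop}

\begin{proof}
If $i<j$ belong to the same run, their factor in \eqref{eq:P} is
\begin{equation}
(1-x_i/x_j)^2=-(x_i/x_j)(1-x_i/x_j)(1-x_j/x_i).
\end{equation}
Let $x^\xi$ be the product of the $x_i/x_j$ over these pairs.
By Weyl's integration formula, $P_\tau^\xi(N)$ is $\pm\prod h!$ times the dimension of the
space of semi-invariants of weight $N\theta$.
So its degree is $\dim Q_\tau$, and Proposition \ref{prop:lower} applies.
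\end{proof}

In particular, the existence criterion of \cite{Y1} and \cite{Ma} remains sufficient
without any minimality.

\begin{cor}
Assume that $\deg v>0$, and put $\chi:=\chi(v_0,v)$. If $k\geq\max\{\chi,1\}$ and
\begin{equation}
2k(k-\chi)\leq\langle v^2\rangle+2,
\end{equation}
then $W^k(v)$ is non-empty.
\end{cor}

\begin{proof}
The vector $u:=v-kv_0$ satisfies $\langle u^2\rangle\geq-2$ and
$\langle v_0,u\rangle=2k-\chi\geq k$. Since $\deg v>0$, we have $\theta(v_0)>0$.
If $u$ is a Schur vector, then $\tau=(v_0,\dots,v_0,u)$ lies in $\cT^k(v)$ for small
$\varepsilon$, and $Q_\tau$ is the Grassmannian of $k$-dimensional quotients of
$\mathbb{C}^{2k-\chi}$.
Otherwise $u=hu'$ with $u'$ primitive and isotropic,
and we replace $u$ by $h$ copies of $u'$.
In a general representation, any $j$ of the $h$ sources generate a subspace of the sink of
dimension $\min\{k,j(2k-\chi)/h\}\geq jk/h$. So it is semi-stable.
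\end{proof}

\subsection{A locus of negative expected dimension}

Negative pairings in \eqref{eq:P} come from homomorphisms between HN factors.
The following example shows their effect.

\begin{ex}
Let $(H^2)=2g-2$, $E_0=\mathcal{O}_X$, $v=(0,2H,0)$ and $k=g+1$.
The expected dimension of $W^k(v)$ is $8g-6-(g+1)^2$, which is negative for $g\geq5$.
Let $\tau$ consist of $k$ copies of $v_0$ followed by the $(-2)$-vectors
\begin{equation}
u_1=(-g,H,-1),\qquad u_2=(-1,H,-g).
\end{equation}
Then $\tau\in\cT^k(v)$, $\langle v_0,u_i\rangle=k$ and $\langle u_1,u_2\rangle=-h$,
where $h:=g^2-2g+3$.
The weight $\theta$ is a positive multiple of $a_1\rk-\chi$,
so $q:=-N\theta(u_2)$ lies between $0$ and $N\theta(v_0)$.
Take $\xi$ as in Proposition \ref{prop:quiver}. Cauchy's formula gives
\begin{equation}
\pm\frac{P_\tau^\xi(N)}{k!}=
\sum_j(-1)^j\binom hj\dim\Sym^{q-j}\mathbb{C}^{k^2}=\dim\Sym^q\mathbb{C}^{4g-2}.
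\end{equation}
Hence $\dim W^k(v)\geq4g-3$.
This is the Hilbert function of the linear system $|2H|\cong\mathbb{P}^{4g-3}$,
and the sheaves $\mathcal{O}_C(H)$, $C\in|2H|$, do have $g+1$ sections.
\end{ex}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:form}}

We shall prove (1) in the following form, by induction on $\delta$ and for all products
$\fM$ at once.
Let $Y$ be a proper algebraic space over $M$ of dimension at most $\delta$,
$L$ a line bundle on $Y$, and $F$ a coherent sheaf on $\fM_Y:=\fM\times_MY$.
Then $\lambda_e(F\otimes L^N)$ is a polynomial of degree at most $\delta-2e$.
All stacks in this appendix are classical.

We write $F\equiv F'$ if the two functions of $N$ differ by a polynomial of degree less than
$\delta-2e$.
By d\'evissage we may assume that $Y$ is integral, with function field $K$.
By the localization sequence and the induction hypothesis, $F\equiv F'$ whenever
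$F$ and $F'$ have the same class in the Grothendieck group $G(\fM_K)$ of coherent sheaves.
If $Y'\to Y$ is an alteration of degree $q$ and $F'$ is the ordinary pull-back of $F$,
then the direct image of $F'$ has the generic class $q[F]$, so $F'\equiv qF$.
Thus we may assume that $Y$ is smooth and projective,
and we may replace $K$ by any finite extension.

(I) Assume that all $A_i$ are stable at the generic point.
Then $\fM_K$ is a $\Gm^n$-gerbe.
We claim that $\pi:\fM_Y\to Y$ has a section after an alteration.
Take the closure of $\fM_K$ in $\fM_Y$ and rigidify it by $\Gm^n$.
The result has the good moduli space $Y$ and is generically isomorphic to $Y$.
By Edidin and Rydh \cite{ER}, it receives a birational morphism from a Deligne--Mumford
stack whose coarse moduli space is proper over $Y$.
We cover this stack generically finitely by a smooth projective variety on which the gerbe
is trivial at the generic point, and hence everywhere. This proves the claim.

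Let $s$ be a section. It is affine, because $\fM_Y$ has affine diagonal.
Let $Q_w$ be the part of weight $w$ of the quasi-coherent sheaf $s_*\mathcal{O}_Y$.
It has generic rank one, and by the projection formula
\begin{equation}\label{eq:section}
\pi_*(Q_w\otimes E^{[e]})=s^*\bigl((E^{[e]})_{-w}\bigr)
\end{equation}
on $Y\times X^{2e}$, where the subscript denotes the summand of weight $-w$.
The sheaf $Q_w$ is the directed union of its coherent subsheaves $Q'_w$ of generic rank one.
For $Q'_w$ large, \eqref{eq:section} also holds with $Q'_w$ in place of $Q_w$.
Indeed, \'etale locally on $Y\times X^{2e}$ the stack is a quotient of an affine scheme by a
reductive group \cite{AHR}, $E^{[e]}$ is a bounded complex of vector bundles $\mathcal{V}$,
and $\pi_*$ is exact.
The subsheaves $\pi_*(Q'_w\otimes\mathcal{V})$ of the coherent sheaf $s^*\mathcal{V}$
then stabilize.

By the Grothendieck--Riemann--Roch theorem, $\lambda_e(Q'_w\otimes L^N)$ is the coefficient
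of $x^{-w}$ in
\begin{equation}
\int_Y\td(Y)\ch(L^N)\Bigl(\sum_ix_i\int_X\ch(A_i)\,\omega\Bigr)^e
\Bigl(\sum_ix_i^{-1}\int_X\ch(A_i^\vee)\,\overline\omega\Bigr)^e.
\end{equation}
The inner integrals have no term in $H^0(Y)$, since $\omega$ is orthogonal to $\NS(X)$.
Their terms in $H^2(Y)$ are $\eta(A_i)$ and $\overline{\eta(A_i)}$.
So we get a polynomial of degree at most $\delta-2e$.
The classes of the $Q'_w$ form a basis of $G(\fM_K)$.
This proves (1) in the present case, and it also proves (2).

(II) In general, we enlarge $K$ so that the stable factors $B_1,B_2,\dots$ of the geometric
generic point are defined over $K$.
Choose, for each $i$, an order of the stable factors of $A_i$, counted with multiplicity.
Let $\fF$ be the stack of flags in $A_1,\dots,A_n$ with the corresponding Mukai vectors.
It is proper over $\fM$, and taking graded pieces maps it to another product $\fM'$ of
stacks of semi-stable objects, with good moduli space $M'$.
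After a modification of $Y$, the ordered factors define a morphism $Y\to M'$ over $M$.
With $\fF_Y:=\fF\times_{M'}Y$, we get
\begin{equation}
\fM_Y\overset{p}{\longleftarrow}\fF_Y\overset{g}{\longrightarrow}\fM'_Y,
\end{equation}
where $p$ is proper and $\fM'_Y$ is as in (I).

We claim that $G(\fM_{\overline K})$ is generated by the images of $p_*$ for the finitely
many orders. We use noetherian induction on the support.
Let $F$ be a coherent sheaf on an integral closed substack $\fN$.
Some $B_j$ maps non-trivially to $A_i$ at the generic point of $\fN$.
On a dense open substack, $\Hom(B_j,A_i)$ is a vector bundle, and
$B_j\otimes\Hom(B_j,A_i)$ is a family of subobjects of $A_i$ with semi-stable quotients.
Repeating this, we obtain a dense open $\fN^\circ$ on which every $A_i$ is filtered with
graded pieces $B_j\otimes\mathcal{V}$, the $\mathcal{V}$ being vector bundles.
The product of the complete flag bundles of the $\mathcal{V}$ maps properly to
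$p^{-1}(\fN^\circ)$ for one of the orders.
We pull $F$ back to this product, push it forward to $p^{-1}(\fN^\circ)$,
and extend the class to $p^{-1}(\fN)$.
Its image under $p_*$ agrees with $[F]$ on $\fN^\circ$, which proves the claim.

After a finite extension of $K$, it is thus enough to treat $\mathbf{R}p_*F'$ for a coherent
sheaf $F'$ on $\fF_Y$.
The class of $p^*E$ is that of $g^*E'$, where $E'$ is the sum of the universal objects on
$\fM'$. So $\lambda_e(\mathbf{R}p_*F'\otimes L^N)$ can be computed on $\fM'_Y$ from
$\mathbf{R}g_*F'$, and only finitely many weights of this complex contribute.

It remains to see that each weight has bounded coherent cohomology.
The morphism $g$ is a composite of morphisms which forget one extension.
Locally on its target, each of them is the quotient of an affine cone of finite type by a
vector group, and the scalars of the subobject act with weight one on the cone and on
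the group.
The direct image of a coherent sheaf is computed by the Chevalley--Eilenberg complex,
which is bounded and coherent in each weight.
We can therefore apply (I) to $\fM'_Y$, and the proof is complete. \qed

\end{document}
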